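\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fc}{\mathfrak c}
\newcommand{\eps}{\varepsilon}
\newcommand{\tRe}{\operatorname{Re}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\sumh}{\sideset{}{^h}\sum}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title{Moments of automorphic $L$-functions in the degree aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $L$-functions of cusp forms on $GL(n)$ over $\Q$ that are ramified at one fixed prime $p$, as $n\to\infty$. For every $k$, and every $p$ that is large in terms of $k$, we prove an unconditional asymptotic formula for the $2k$-th moment of this family, with harmonic weights and a short average on the critical line. The leading constant is the one predicted by Keating and Snaith.
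\end{abstract}

\maketitle

\section{Introduction}

The moment problem asks for the mean value of a power of an $L$-function over a family. Its oldest instance is
$$I_k(T)=\int_0^T|\zeta(\tfrac12+it)|^{2k}\,dt,$$
which has been evaluated only for $k=1$ and $k=2$. Keating and Snaith \cite{KS} conjectured that $I_k(T)\sim a_k\gamma_kT(\log T)^{k^2}$, where $a_k$ is an Euler product and
\begin{equation}\label{gamma}
\gamma_k=\prod_{j=0}^{k-1}\frac{j!}{(j+k)!}
\end{equation}
comes from random unitary matrices. The integers $(k^2)!\,\gamma_k$ begin $1,2,42,24024$. The same constants should occur in every family with unitary symmetry \cite{CFKRS}.

The third and fourth constants have been reached by enlarging the family. Conrey, Iwaniec and Soundararajan \cite{CIS} obtained $42$ for Dirichlet $L$-functions averaged over characters, moduli and a short piece of the critical line. Chandee, Li, Matom\"aki and Radziwi\l\l{} \cite{CLMR6} later removed the last average. The constant $24024$ was found in the same family, with the short average, under GRH in \cite{CL8} and unconditionally in \cite{CLMR8}. In degree two, Chandee and Li \cite{CL} evaluated the sixth moment of the newforms on $\Gamma_1(q)$, again with a short average, and they bounded the eighth moment in \cite{CL2}. In these works the constant emerges from a long computation of off-diagonal main terms, which is tied to one value of $k$.

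More is known over function fields. For example, the $k$-th moment of quadratic $L$-functions has been evaluated for every $k$, provided the constant field is large in terms of $k$ \cite{BDPW,MPPR}. Over $\Q$, moments in higher rank have been studied by Blomer \cite{B1}, Jana \cite{Ja} and Nelson \cite{Ne}, always with the rank fixed. We know of no published asymptotic formula over a number field that covers every $k$, and of none in which the degree of the $L$-functions is the large parameter.

Here we fix the ramification and let the degree grow. Let $p$ be a prime. Let $\mathcal F_n$ be the set of cuspidal automorphic representations $\pi$ of $GL_n(\A_\Q)$, with central character of finite order, such that
\begin{itemize}
\item $\pi_q$ is unramified for every prime $q\ne p$;
\item $\pi_p$ is a simple supercuspidal representation, so that $\pi$ has conductor $p^{n+1}$;
\item $\pi_\infty$ is induced from characters $\sgn(\cdot)|\cdot|^{\mu_1},\dots,\sgn(\cdot)|\cdot|^{\mu_n}$.
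\end{itemize}
We write
$$\sumh_{\pi\in\mathcal F_n}x_\pi=\sum_{\pi\in\mathcal F_n}w(\pi)x_\pi$$
for the harmonic average. The weights are defined in \eqref{weights}. They are the spectral weights of one Poincar\'e series, as in the formulas of Petersson and Kuznetsov. They are non-negative, have sum $1$, and do not depend on $k$.

With $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$, the logarithm of the analytic conductor at height $t$ is
$$\cL_\pi(t)=(n+1)\log p+2\sum_{j=1}^n\tRe\frac{\Gamma_\R'}{\Gamma_\R}(\tfrac32+it+\mu_j).$$
We will show that $\cL_\pi(t)\sim n(\log p+\fc(t))$ for almost all $\pi$, where $\fc$ is a continuous function that does not depend on $p$. Thus the $n$-th root of the conductor stays bounded. For $n>k$ the arithmetic factor of the family is $(1-1/p)^{k^2}$, and the prediction of \cite{KS,CFKRS} reads as follows.

\begin{conj}\label{conj}
For fixed $k$, $p$ and $t$, as $n\to\infty$,
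$$\sumh_{\pi\in\mathcal F_n}|L(\tfrac12+it,\pi)|^{2k}\sim\gamma_k\Big(1-\frac1p\Big)^{k^2}\big(n(\log p+\fc(t))\big)^{k^2}.$$
\end{conj}

We prove this for every $k$ after a short average over $t$.

\begin{thm}\label{main}
Let $k\ge1$ be an integer and let $p\ge p_0(k)$ be a fixed prime. Let $I=I_n\subset[-1,1]$ be intervals with $n|I|\to\infty$. Then, as $n\to\infty$,
$$\sumh_{\pi\in\mathcal F_n}\int_I|L(\tfrac12+it,\pi)|^{2k}\,dt\sim\gamma_k\Big(1-\frac1p\Big)^{k^2}\int_I\big(n(\log p+\fc(t))\big)^{k^2}dt.$$
At the central point itself, for all large $n$,
$$\sumh_{\pi\in\mathcal F_n}|L(\tfrac12,\pi)|^{2k}=\gamma_k\Big(1-\frac1p\Big)^{k^2}\big(n(\log p+\fc(0))\big)^{k^2}\Big(1+O_k\Big(\frac1{\sqrt{\log p}}\Big)\Big).$$
\end{thm}

The zeros have mean spacing $\asymp1/n$. So $I$ need only contain an unbounded number of zeros, whereas the averages in \cite{CIS,CL} have length $\asymp1$. The condition $p\ge p_0(k)$ plays the part of the large constant field in \cite{BDPW,MPPR}.

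The theorem falls short of Conjecture \ref{conj} in two ways: $p$ must be large in terms of $k$, and the formula at a single point has a small relative error that does not tend to zero with $n$. We obtain only the leading term, with no rate of convergence. We prove nothing new about families of fixed degree, such as the eighth moment for $\Gamma_1(q)$.

\subsection{Outline of paper}
We never compute an off-diagonal main term. Let $S(y)$ be a smooth version of $\sum\lambda_\pi(d)d^{-1/2-it}$ over $\log d\approx y$, as defined in Section \ref{sec:fe}. Then $L^k$ is an integral of the products $S(y_1)\cdots S(y_k)$. In place of these we study the determinants
$$\det\big(S^{(j-1)}(y_i)\big)_{1\le i,j\le k}.$$
They are analogues of the Schur functions with which Bump and Gamburd \cite{BG} compute moments of characteristic polynomials. Sawin \cite{Sa} has used such a decomposition for $L$-functions over function fields.

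Our main arithmetic result is Proposition \ref{orth}. It says that only diagonal terms contribute to the mean square of a determinant, as long as each $e^{y_i}$ is somewhat smaller than the conductor. The total length may be close to the $k$-th power of the conductor. The diagonal terms are evaluated in Section \ref{sec:diag}.

The reason for this orthogonality is geometric. In Section \ref{sec:off} we show that off-diagonal terms can only come from lattices of rank $k$ with a very short vector. This refines the vanishing of Kloosterman terms exploited by Blomer \cite{B2} and by Assing and Blomer \cite{AB}. In Section \ref{sec:proof} we recognise the coefficients of a determinant as the Fourier coefficients of an incomplete Eisenstein series on $GL(k)$, which is negligible on such lattices. Incomplete Eisenstein series are used to represent powers of an $L$-function in \cite{Ne} as well. All of this analysis takes place on $GL(k)$, and so it is uniform in $n$.

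It remains to pass from determinants back to products. In Section \ref{sec:poly} we deduce that the moments grow at most like a power of $n$. In Section \ref{sec:end} we pass to a limit. The difference between the shifted moment and its prediction becomes the Fourier transform of a compactly supported distribution on $\R^{2k}$, which is symmetric by the functional equation. The convex hull of its support turns out to have no possible extreme point, so it vanishes.

Appendix \ref{app:toda} shows that the archimedean conductor concentrates. Appendix \ref{app:eis} contains the summation formula that replaces Voronoi summation.

\section{Notation and the shifted moments}\label{sec:not}

Throughout, $p$ is large in terms of $k$, and $n$ is large in terms of $k$ and $p$. Implied constants may depend on $k$ and $p$ unless we say otherwise. Constants written $C$ or $C_A$, and those in $O_k$ and $\ll_k$, depend on neither $p$ nor $n$. We put
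$$\cL=(n+1)\log p,\qquad\Delta(x)=\prod_{i<j}(x_j-x_i),\qquad\Sigma x=\sum_ix_i.$$

Let $G_j=GL_j$, embedded in $G=G_n$ as the top left block. Let $N_j\subset G_j$ be the upper unitriangular group, and $N=N_n$. Let $P_j\subset G_j$ be the group of matrices with last row $e_j=(0,\dots,0,1)$. For triangular $b$ with diagonal entries $b_i$, put $\delta_j(b)=\prod|b_i|^{j+1-2i}$. Let $Z\subset G(\R)$ be the group of positive scalars. Let $\psi$ be the standard character of $\A/\Q$, and write $\psi(u)=\psi(\sum u_{i,i+1})$ for $u\in N$. Adelic quotients of unipotent groups have volume one.

Let $J\subset G(\Q_p)$ be the compact open group of all $\kappa$ with
$$(\kappa-1)_{ij}\in p^{i-j}\Z_p\quad(i<j),\qquad(\kappa-1)_{ij}\in p^{i-j+1}\Z_p\quad(i\ge j),$$
and put $\chi(\kappa)=\psi(\kappa_{12}+\dots+\kappa_{n-1,n}+p^{-n-1}\kappa_{n1})$. Then $J$ is the conjugate of the pro-$p$ Iwahori subgroup by $\operatorname{diag}(p,\dots,p^n)$, and $\chi$ is an affine generic character. We use two facts from \cite[\S9]{GR} and \cite{KL}. The representation compactly induced from $\chi$ has no non-zero proper Jacquet module. Every irreducible representation containing $\chi$ or $\bar\chi$ is simple supercuspidal, of conductor $p^{n+1}$.

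Put $w_i=\min(i,n+1-i)$, and let $\mathscr A\subset G(\R)$ be the set of positive diagonal matrices $a$ with $|\log a_i|\le w_i$ for all $i$. For a smooth function $f$ supported in $\mathscr A$, define $\Psi_f$ on $G(\A)$ by
$$\Psi_f(ua\kappa)=\psi(u)\,\delta_n^{1/2}(a)f(a)\,\det(\kappa_\infty)\chi(\kappa_p)$$
for $u\in N(\A)$, $a\in\mathscr A$ and $\kappa\in\mathcal K:=O(n)\times J\times\prod_{q\ne p}G(\Z_q)$, and by zero elsewhere. The Poincar\'e series
$$\mathcal P_f(g)=\int_Z\sum_{\gamma\in N(\Q)\backslash G(\Q)}\Psi_f(\gamma zg)\,\frac{dz}z$$
has compact support in $ZG(\Q)\backslash G(\A)$. By the two facts above it is cuspidal, and its spectrum lies in $\mathcal F_n$.

Fix a smooth $\beta:\R\to[0,1]$ that is supported in $[-1,1]$ and equals $1$ near $0$. Put
$$\rho(a)=e^{-a^2-a^{-2}},\qquad\rho_i(a)=\rho(a)\beta\Big(\frac{\log a}{w_i}\Big),\qquad f_0(a)=\prod_{i=1}^n\rho_i(a_i).$$
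Write $\Psi=\Psi_{f_0}$ and $\mathcal P=\mathcal P_{f_0}$. Lemma \ref{support} will show that $\mathcal P\ne0$. The harmonic weights are
\begin{equation}\label{weights}
w(\pi)=\frac1{\|\mathcal P\|^2}\sum_\phi\Big|\int_{ZG(\Q)\backslash G(\A)}\mathcal P\phi\Big|^2,
\end{equation}
where $\phi$ runs over an orthonormal basis of $\pi$. By Rankin--Selberg theory, $w(\pi)$ is $1/L(1,\pi,\mathrm{Ad})$ times local factors at $p$ and $\infty$, but we will not need this.

We next describe the main term. For $\ell>0$ and $x,x'\in\R^k$, let
$$R_\ell(x,x')=\frac1{\Delta(x)\Delta(x')}\det\Big(\int_0^\ell e^{-i(x_i-x'_j)y}\,dy\Big)_{i,j}.$$
For a distribution $T$ in $(y,y')\in\R^k\times\R^k$, put $\widehat T(x,x')=T(e^{-ix\cdot y+ix'\cdot y'})$. Let $D=\Delta(\partial_y)\Delta(\partial_{y'})$.

\begin{lem}\label{rmt}
We have $R_\ell(0,0)=\gamma_k\ell^{k^2}$, and $e^{i\ell(\Sigma x-\Sigma x')/2}R_\ell(x,x')$ is symmetric in all $2k$ variables. Moreover $R_\ell=\widehat T_\ell$ for a distribution $T_\ell$ supported in $[0,\ell]^{2k}\cap\{\Sigma y=\Sigma y'\}$, and
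$$DT_\ell(\varphi\otimes\overline{\varphi'})=\cQ_\ell(\varphi,\varphi'):=\sum_{\varsigma\in S_k}\sgn(\varsigma)\int_{[0,\ell]^k}\varphi(y)\overline{\varphi'(\varsigma y)}\,dy.$$
\end{lem}

\begin{proof}
By the dual Cauchy identity and the orthogonality of Schur functions (see \cite{BG}), followed by the Cauchy--Binet formula,
$$\int_{U(M)}\prod_{i=1}^k\det(1-z_iU)\det(1-z_i'U^{-1})\,dU=\frac{\det\big(\sum_{l<M+k}(z_iz_j')^l\big)}{\Delta(z)\Delta(z')}.$$
Take $z_i=e^{-i\ell x_i/M}$ and $z'_i=e^{i\ell x_i'/M}$, and multiply by $(\ell/M)^{k^2}$. As $M\to\infty$ the right side tends to $R_\ell$, boundedly by H\"older's inequality. The value at the origin is that of \cite{KS}. The symmetry follows from $\det(1-zU)=z^M\det(-U)\det(1-z^{-1}U^{-1})$. The left side is a trigonometric polynomial with frequencies in the stated set, which gives the support. Finally, $D$ multiplies $\widehat T_\ell$ by $\Delta(x)\Delta(x')$.
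\end{proof}

Put $\ell(t)=1+\fc(t)/\log p$, with $\fc$ as in Proposition \ref{arch} below, and define
\begin{align*}
\cE(t;x,x')&=\sumh_{\pi\in\mathcal F_n}\prod_{i=1}^kL\Big(\frac12+it+\frac{ix_i}\cL,\pi\Big)\overline{L\Big(\frac12+it+\frac{ix'_i}\cL,\pi\Big)},\\
\cM(t;x,x')&=(1-1/p)^{k^2}\cL^{k^2}R_{\ell(t)}(x,x').
\end{align*}
We write $\cE(t)$ and $\cM(t)$ when $x=x'=0$. Theorem \ref{main} is a special case of the following result.

\begin{thm}\label{shifted}
Let $p\ge p_0(k)$ and fix $x,x'\in\R^k$. For $I\subset[-1,1]$ with $n|I|\to\infty$,
$$\int_I\cE(t;x,x')\,dt=\int_I\cM(t;x,x')\,dt+o(|I|n^{k^2}).$$
Also $\cE(t)=\cM(t)\big(1+O_k((\log p)^{-1/2})\big)$ for $|t|\le1$ and all large $n$.
\end{thm}

\section{The functional equation}\label{sec:fe}

Let $\pi\in\mathcal F_n$. By \cite{JS}, the Satake parameters at $q\ne p$ have modulus at most $q^{1/2}$, and $|\tRe\mu_j|\le1/2$. The local factor at $p$ is $1$, and $\{-\mu_j\}=\{\bar\mu_j\}$. By \cite{GJ}, $L(s,\pi)$ is entire of finite order and
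\begin{equation}\label{fe}
L(\tfrac12+\alpha,\pi)=\epsilon_\pi e^{-\alpha\cL}X_\pi(\alpha)\overline{L(\tfrac12-\bar\alpha,\pi)},\qquad X_\pi(\alpha)=\prod_{j=1}^n\frac{\Gamma_\R(\frac32-\alpha+\bar\mu_j)}{\Gamma_\R(\frac32+\alpha+\mu_j)},
\end{equation}
with $|\epsilon_\pi|=1$. For real $t$ the factor $\epsilon_\pi e^{-it\cL}X_\pi(it)$ has modulus one, and its argument has derivative $-\cL_\pi(t)$. Put $\cC(\pi)=\prod_j(2+|\mu_j|)$. The next proposition is proved in Appendix \ref{app:toda}.

\begin{prop}\label{arch}
For every $A>0$,
\begin{equation}\label{Cmom}
\sumh_{\pi\in\mathcal F_n}\cC(\pi)^A\le C_A^n.
\end{equation}
There is a continuous function $\fc$, independent of $p$, with the following property. For all $\eps,A>0$, the $\pi$ such that $|\cL_\pi(t)-n(\log p+\fc(t))|>\eps n$ for some $|t|\le3$ have total weight $O_{\eps,A}(n^{-A})$.
\end{prop}

Stirling's formula gives
\begin{equation}\label{logder}
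|X_\pi'(\alpha)/X_\pi(\alpha)|\le C\big(\log\cC(\pi)+n\log(2+|\alpha|)\big)\qquad(|\tRe\alpha|\le\tfrac12),
\end{equation}
and $|X_\pi(-\frac32+i\tau)|\le C^n\cC(\pi)^{3/2}(2+|\tau|)^{3n/2}$. Also $|L(s,\pi)|\le\zeta(\frac32)^n$ for $\tRe s\ge2$. The Phragm\'en--Lindel\"of principle, applied to $L(\frac12+\alpha,\pi)(\alpha+4)^{-2n}$, now gives
\begin{equation}\label{convex}
|L(\tfrac12+\sigma+i\tau,\pi)|\le p^{2n}\cC(\pi)^2(2+|\tau|)^{2n}\qquad(\sigma\ge-\tfrac32).
\end{equation}

The exponent of $\tau$ here grows with $n$, so we need a smoothing that decays equally fast. Let
$$r=\lceil\log^2p\rceil,\qquad K(\alpha)=\Big(\frac{\sinh(\alpha/r)}{\alpha/r}\Big)^{nr}.$$
This is the Laplace transform of an even probability density $\check K$ on $[-n,n]$. We have
\begin{equation}\label{Kbound}
|K(\sigma+i\tau)|\le e^{n|\sigma|}\min\big(1,(r/|\tau|)^{nr}\big),
\end{equation}
and $K(z/\cL)\to1$ for fixed $z$. For $|t|\le4r$ define
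$$S(y)=S_{\pi,t}(y)=\sum_{d\ge1}\frac{\lambda_\pi(d)}{d^{1/2+it}}\check K(y-\log d)=\frac1{2\pi i}\int_{(2)}K(\alpha)L(\tfrac12+it+\alpha,\pi)e^{y\alpha}\,d\alpha.$$

\begin{lem}\label{Slem}
Let $|t|\le4r$. For $|\sigma|\le3/2$ and $|\tau|\ge3r$,
\begin{equation}\label{tail}
|K(\sigma+i\tau)L(\tfrac12+\sigma+it+i\tau,\pi)|\le p^{-2n}\cC(\pi)^2(1+|\tau|)^{-n}.
\end{equation}
The function $S(y)$ vanishes for $y<-n$, and
\begin{equation}\label{Sbound}
|S(y)|\le p^{3n}\cC(\pi)^2e^{-3y/2}.
\end{equation}
For $\tRe\alpha>-3/2$ we have $\int S(y)e^{-\alpha y}\,dy=K(\alpha)L(\frac12+it+\alpha,\pi)$.
\end{lem}

\begin{proof}
The first bound follows from \eqref{convex} and \eqref{Kbound}, since $3^r$ exceeds any fixed power of $p$. For the second, move the contour to $\tRe\alpha=-3/2$. The last claim is Laplace inversion.
\end{proof}

\section{Setup for the proof of Theorem \ref{shifted} and diagonal terms}\label{sec:diag}

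Call a complex measure $\nu$ on $\R^k$ \emph{admissible} if it has total variation $O(1)$ and compact support in $(-\infty,\cL-2n]^k$. Put $g_\nu(\alpha)=\prod_iK(\alpha_i)\int e^{y\cdot\alpha}\,d\nu(y)$ and
$$F_\nu(\pi)=\int\det\big(S^{(j-1)}(y_i)\big)\,d\nu(y)=\frac1{(2\pi i)^k}\int g_\nu(\alpha)\Delta(\alpha)\prod_{i=1}^kL(\tfrac12+it+\alpha_i,\pi)\,d\alpha.$$

Let $m=(m_1,\dots,m_k)$ run over tuples of positive integers prime to $p$ with $m_k\mid\dots\mid m_1$, and put $|m|=m_1\cdots m_k$. For each prime $q$, the valuations of the $m_i$ form a partition. Let $\lambda_\pi(m)$ be the product over $q$ of the corresponding Schur polynomials, evaluated at the Satake parameters of $\pi_q$. Define $\sigma_\alpha(m)$ in the same way from $(q^{-\alpha_1},\dots,q^{-\alpha_k})$. Cauchy's identity gives
$$\prod_iL(s+\alpha_i,\pi)=\sum_m\frac{\sigma_\alpha(m)\lambda_\pi(m)}{|m|^s},\qquad\prod_{i,j}\zeta^{(p)}(s+\alpha_i+\alpha_j')=\sum_m\frac{\sigma_\alpha(m)\sigma_{\alpha'}(m)}{|m|^s},$$
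where $\zeta^{(p)}(s)=(1-p^{-s})\zeta(s)$. Hence $F_\nu(\pi)=\sum_mc_\nu(m)\lambda_\pi(m)$, with
\begin{equation}\label{cnu}
c_\nu(m)=\frac{|m|^{-1/2}}{(2\pi i)^k}\int g_\nu(\alpha)\Delta(\alpha)\sigma_{\alpha+it}(m)\,d\alpha.
\end{equation}
Here $\sigma_\alpha(m)$ is a sum of terms $\prod d_i^{-\alpha_i}$ with $\prod d_i=|m|$. Such a term contributes only if every $\log d_i\le\cL-n$. So $c_\nu$ is supported on $|m|\le M:=e^{k\cL}$.

\begin{prop}\label{orth}
For admissible $\nu,\nu'$ and $|t|\le4r$,
$$\sumh_{\pi\in\mathcal F_n}F_\nu(\pi)\overline{F_{\nu'}(\pi)}=\sum_mc_\nu(m)\overline{c_{\nu'}(m)}+O(e^{-n}).$$
\end{prop}

We prove this in Sections \ref{sec:off} and \ref{sec:proof}. First we evaluate the diagonal sum.

\begin{lem}\label{diag}
For admissible $\nu$ we have $\sum_m|c_\nu(m)|^2\ll n^{k^2}$. Let $\varphi,\varphi'$ be fixed smooth functions with compact support in $(-\infty,\ell')^k$, where $0<\ell'\le1-2/\log p$. Let $\nu,\nu'$ be the images of $\varphi(y)dy$ and $\varphi'(y)dy$ under $y\mapsto\cL y$. Then, for any $\ell\ge\ell'$,
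$$\cL^k\sum_mc_\nu(m)\overline{c_{\nu'}(m)}\longrightarrow(1-1/p)^{k^2}\cQ_\ell(\varphi,\varphi').$$
\end{lem}

\begin{proof}
With all contours on the line $\tRe=1/\cL$, the sum equals
$$\frac1{(2\pi i)^{2k}}\iint g_\nu(\alpha)\overline{g_{\nu'}(\overline{\alpha'})}\Delta(\alpha)\Delta(\alpha')\prod_{i,j}\zeta^{(p)}(1+\alpha_i+\alpha'_j)\,d\alpha\,d\alpha'.$$
Each zeta factor is $O(\cL)$, so the first claim follows from \eqref{Kbound}.

For the second, put $\alpha=z/\cL$ and $\alpha'=z'/\cL$. The Laplace transforms of $\varphi$ and $\overline{\varphi'}$ decay rapidly on vertical lines. By dominated convergence we may replace $K$ by $1$ and each zeta factor by $(1-1/p)\cL/(z_i+z_j')$. The total power of $\cL$ is $-2k-k(k-1)+k^2=-k$. Cauchy's determinant formula gives
$$\frac{\Delta(z)\Delta(z')}{\prod_{i,j}(z_i+z'_j)}=\det\Big(\int_0^\infty e^{-(z_i+z_j')y}\,dy\Big),$$
and Laplace inversion completes the proof.
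\end{proof}

\section{Setup for the off-diagonal terms}\label{sec:off}

Let $t_m\in G_k(\A)$ equal $\operatorname{diag}(m_1,\dots,m_k)$ at each prime $q\ne p$, and the identity at $p$ and $\infty$. We call
\begin{equation}\label{std}
g=u\,t_m\,a\,\kappa\qquad(u\in N(\A),\ a\in\mathscr A,\ \kappa\in\mathcal K)
\end{equation}
a \emph{standard point}. Define $\Psi_\nu(g)=c_\nu(m)\delta_n^{1/2}(t_m)\Psi(ua\kappa)$ at such points, and $\Psi_\nu=0$ elsewhere. Let $\mathcal P_\nu$ be the Poincar\'e series formed from $\Psi_\nu$.

By Shintani's formula \cite{Sh,CS}, the normalized unramified Whittaker function of $\pi$ takes the value $\delta_n^{1/2}(t_m)\lambda_\pi(m)$ at $t_m$. Unfolding gives $\int\mathcal P_\nu\phi=F_\nu(\pi)\int\mathcal P\phi$ for $\phi\in\pi$. Therefore
\begin{equation}\label{parseval}
\sumh_{\pi\in\mathcal F_n}F_\nu(\pi)\overline{F_{\nu'}(\pi)}=\frac{\langle\mathcal P_\nu,\mathcal P_{\nu'}\rangle}{\|\mathcal P\|^2}.
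\end{equation}

We carry out the sum over $\gamma$ in stages. Write $u^{(j)}$ for the top left $j\times j$ block of $u$. Put $N^{(j)}=\{u\in N:u^{(j)}=1\}$ and $H_j=G_jN^{(j)}$, so that $H_0=N$ and $H_{n-1}=P_n$. For $0\le j<n$, let $\mathcal S_j$ be the space of bounded measurable functions $\Phi$ with compact support on $H_j(\Q)\backslash G(\A)$ such that $\Phi(ug)=\psi(u)\Phi(g)$ for $u\in N^{(j+1)}(\A)$. Thus $\Psi_f$ and $\Psi_\nu$ lie in $\mathcal S_0$. For $\Phi\in\mathcal S_j$ put
$$\Phi^Z(g)=\int_Z\Phi(zg)\,\frac{dz}z,\qquad\mathcal P[\Phi](g)=\sum_{\gamma\in H_j(\Q)\backslash G(\Q)}\Phi^Z(\gamma g).$$
The norms of $\Phi$ and $\Phi^Z$ are the $L^2$ norms on $H_j(\Q)\backslash G(\A)$ and $ZH_j(\Q)\backslash G(\A)$ respectively.

\begin{lem}\label{planch}
For $j\le n-2$, summation over $H_j(\Q)\backslash H_{j+1}(\Q)$ maps $\mathcal S_j$ to $\mathcal S_{j+1}$. It preserves $\|\Phi\|$, $\|\Phi^Z\|$ and $\mathcal P[\Phi]$.
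\end{lem}

\begin{proof}
The cosets are represented by $\gamma\in P_{j+1}(\Q)\backslash G_{j+1}(\Q)$. Let $x\in\A^{j+1}$ act on the left through the unipotent matrix with $x$ above the diagonal in column $j+2$. The term $\Phi(\gamma g)$ is then multiplied by $\psi(e_{j+1}\gamma x)$. These characters of $(\A/\Q)^{j+1}$ are distinct for distinct cosets, so the cross terms integrate to zero. The remaining terms unfold.
\end{proof}

For $x\in\A^k$, let $\|x\|$ be the product of the Euclidean norm at $\infty$ and the maximum norms at the primes. We call a standard point \emph{thick} if it has a representation \eqref{std} in which $h=u^{(k)}t_m$ satisfies
\begin{equation}\label{thick}
\|vh\|\ge p^{2k-n}\quad\text{for all non-zero row vectors }v\in\Q^k.
\end{equation}
In the next lemma we allow $k=0$, in which case every standard point is thick.

\begin{lem}\label{support}
Suppose that $\Phi,\Phi'\in\mathcal S_j$ vanish outside the $H_j(\Q)$-translates of the standard points with $|m|\le M$. Then
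$$\|\mathcal P[\Phi]\|^2\ll M\|\Phi^Z\|^2,\qquad\|\Phi^Z\|^2\le2\|\Phi\|^2.$$
If they vanish outside the translates of the thick points, then $\langle\mathcal P[\Phi],\mathcal P[\Phi']\rangle=\langle\Phi^Z,\Phi'^Z\rangle$.
\end{lem}

\begin{proof}
By Lemma \ref{planch} we may take $j=n-1$. Where $\Phi(g)\neq0$, the row $e_ng_\infty$ has length in $[1/e,e]$. The second bound follows by Cauchy--Schwarz.

Let $\mathcal B$ be the set of $x\in\A^n$ that are integral at all $q\ne p$, lie in $e_nJ$ at $p$, and satisfy $|x_i|\le e^{1+w_i}$ at $\infty$. At $p$ this forces $(x-e_n)_i\in p^{n+1-i}\Z_p$. For a standard point \eqref{std}, put
$$\mathcal V=\{v\in\Q^n:\ vut_m\in\mathcal B\}.$$
This set contains $e_n$.

An element of $\mathcal V$ is determined by the vector $v^{(k)}$ of its first $k$ coordinates. Indeed, suppose that two elements first differ in a coordinate $i>k$. Their difference there is also the $i$-th coordinate of a difference of two points of $\mathcal B$. So it is an integer divisible by $p^{n+1-i}$, of size at most $2e^{1+w_i}<p^{n+1-i}$. This is a contradiction.

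The first $k$ coordinates of $vut_m$ form the vector $v^{(k)}h$. Given $v_1,\dots,v_{i-1}$ with $i\le k$, the coordinate $v_i$ lies in a coset of $m_i^{-1}\Z$ and in an interval of length $O(1)$. Hence $|\mathcal V|\ll|m|$. Moreover
$$\|v^{(k)}h\|\le\sqrt k\,e^{k+1}p^{k-n-1}<p^{2k-n}.$$
If \eqref{thick} holds, then $v^{(k)}=0$, and so $\mathcal V=\{e_n\}$.

Now fix $g$, and consider the finitely many cosets $P_n(\Q)\gamma$ for which $\Phi^Z(\gamma g)$ or $\Phi'^Z(\gamma g)$ is non-zero. For each one, choose $\gamma$ so that $\gamma g$ is a scalar in $Z$ times a standard point. Under the last hypothesis of the lemma, take this point to be thick. Let $\gamma_0g=zut_ma\kappa$ have the largest scalar, and let $\gamma g=z'u't_{m'}a'\kappa'$ be any other. Then $v=e_n\gamma\gamma_0^{-1}$ determines the coset of $\gamma$, and
$$vut_m=(z'/z)\,a_n'\,e_n\kappa'\kappa^{-1}a^{-1}\in\mathcal B.$$
So there are $O(M)$ cosets in general, and at most one in the thick case. The lemma follows by Cauchy--Schwarz and unfolding.
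\end{proof}

Taking $k=0$ gives $\|\mathcal P_f\|=\|\Psi_f^Z\|$. Since $f_0$ is a product of non-negative functions,
\begin{equation}\label{Pnorm}
\frac{\|\mathcal P\|^2}{\|\Psi\|^2}=\int_0^\infty\prod_{i=1}^n\frac{\langle\rho_i(z\,\cdot),\rho_i\rangle}{\|\rho_i\|^2}\,\frac{dz}z\ge\frac1{Cn}.
\end{equation}
Here the inner products are taken against $da/a$, and we used that each factor is at least $1-C|\log z|$.

\section{Proof of Proposition \ref{orth}}\label{sec:proof}

Put
$$\Phi_\nu(g)=\sum_{\gamma\in N_k(\Q)\backslash P_k(\Q)}\Psi_\nu(\gamma g).$$
By Lemma \ref{planch}, $\Phi_\nu\in\mathcal S_{k-1}$ and $\mathcal P[\Phi_\nu]=\mathcal P_\nu$. The same lemma and the Iwasawa decomposition give
\begin{equation}\label{Phinorm}
\langle\Phi_\nu^Z,\Phi_{\nu'}^Z\rangle=\langle\Psi_\nu^Z,\Psi_{\nu'}^Z\rangle=\|\mathcal P\|^2\sum_mc_\nu(m)\overline{c_{\nu'}(m)}.
\end{equation}
We now show that $\Phi_\nu$ is negligible away from the thick points.

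\begin{lem}\label{decay}
Let $g$ be a standard point \eqref{std} with $|m|\le M$ which is not thick. For every $A>0$,
$$\Phi_\nu(g)\ll_Ae^{-An}\,Y,\qquad\text{where }Y=|m|^{-(n-k)/2}\delta_n^{1/2}(a)\prod_{i>k}\rho_i(a_i).$$
\end{lem}

\begin{proof}
Let $h=u^{(k)}t_m$. Then $|\Phi_\nu(g)|=|\sum_\gamma\Psi_\nu(\gamma ha)|$. We first write this sum in terms of $G_k$ alone.

Let $\xi_p$ be the restriction to $P_k(\Q_p)$ of the component of $\Psi$ at $p$. For $h'\in P_k(\R)$ with Iwasawa decomposition $h'a^{(k)}=u'b\kappa'$, put
$$\xi_\infty(h')=|\det h'|^{-1/2}\,\delta_k^{-1/2}(a^{(k)})\,\psi(u')\,\delta_k^{1/2}(b)\det(\kappa')\prod_{i\le k}\rho_i(b_i).$$
Both functions are smooth and compactly supported modulo $N_k$. Neither depends on $n$, and $\xi_\infty$ stays in a bounded set as $a$ varies.

Let $W_\alpha^0$ be the normalized unramified Whittaker function on $G_k$ at the primes $q\ne p$, so that $W^0_\alpha(t_m)=\delta_k^{1/2}(t_m)\sigma_\alpha(m)$. On $G_k$ we have $\delta_n=\delta_k|\det|^{n-k}$. Each $\gamma h$ has integral last row and adelic determinant of modulus $|m|^{-1}$. So \eqref{cnu} gives
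$$\Psi_\nu(\gamma ha)=\frac{Y|m|^{-1/2}}{(2\pi i)^k}\int g_\nu(\alpha)\Delta(\alpha)\,\xi_\infty(\gamma h)\xi_p(\gamma h)W^0_{\alpha+it}(\gamma h)\,d\alpha.$$

Take the contours $\tRe\alpha_j=2j$. In the notation of Appendix \ref{app:eis}, let $s_\alpha$ be the section with parameter $\alpha+it$ that is given by Lemma \ref{sections} for $\xi_\infty$ and $\xi_p$, and is the normalized spherical vector at every other prime. By the Casselman--Shalika formula \cite{CS}, its Whittaker function at $\gamma h$ is $\xi_\infty\xi_pW^0_{\alpha+it}/\mathcal Z(\alpha)$, where
$$\mathcal Z(\alpha)=\prod_{i<j}\zeta^{(p)}(1+\alpha_j-\alpha_i).$$
Lemma \ref{voronoi} now gives
\begin{equation}\label{eis}
|\Phi_\nu(g)|\le Y\sum_{\gamma\in B_k^-(\Q)\backslash G_k(\Q)}\Big|\int g_\nu(\alpha)\Delta(\alpha)\mathcal Z(\alpha)s_\alpha(\gamma h)\,d\alpha\Big|,
\end{equation}
where $B_k^-$ is the lower triangular group. The factor $\Delta$ cancels the poles of $\mathcal Z$, so each integrand is entire. This is the reason for working with determinants.

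Write $\gamma h=b\kappa'$, with $b\in B_k^-(\A)$ and $\kappa'$ in the standard maximal compact subgroup. By Lemma \ref{sections}, for bounded $\tRe\alpha$,
$$\Delta(\alpha)\mathcal Z(\alpha)s_\alpha(\gamma h)\ll(1+|\alpha|)^{O(1)}\delta_k^{-1/2}(b)\prod_j|b_j|^{\tRe\alpha_j}.$$
Since \eqref{thick} fails, there is a non-zero $v\in\Q^k$ with $\|vb\|<p^{2k-n}$. If $v_i$ is its last non-zero coordinate, then $(vb)_i=v_ib_i$. The product formula gives $|b_i|<p^{2k-n}$.

Move $\alpha_i$ a distance $A$ to the right. By \eqref{Kbound} and admissibility, the bound for $g_\nu$ grows by $e^{A(\cL-n)}$. We gain $|b_i|^A\ll_Ae^{-A\cL}$. The polynomial in $\alpha$ is absorbed by \eqref{Kbound}. Hence
$$\Phi_\nu(g)\ll_AYe^{-An+O(n)}\sum_\gamma\delta_k^{-1/2}(b)\prod_j|b_j|^{2j},$$
where the $O(n)$ does not depend on $A$. The last sum is a fixed, absolutely convergent Eisenstein series on $G_k$, evaluated at $h$. It has moderate growth \cite[II.1.5]{MW}, so it is $\ll|m|^{O(1)}=e^{O(n)}$. Since $A$ is arbitrary, the lemma follows.
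\end{proof}

Let $\mathcal T$ be the union of the $H_{k-1}(\Q)$-translates of the thick points. It is stable under left multiplication by $N^{(k)}(\A)$. So $\Phi_\nu^\flat=\Phi_\nu\mathbf 1_{\mathcal T}$ and $\Phi_\nu^\sharp=\Phi_\nu-\Phi_\nu^\flat$ both lie in $\mathcal S_{k-1}$. Unfolding and applying Lemma \ref{decay}, we find that
$$\|\Phi_\nu^\sharp\|^2=\int_{N(\Q)\backslash G(\A)}\Psi_\nu\overline{\Phi_\nu^\sharp}\ll_Ae^{-An}\|\Psi\|^2\sum_m|c_\nu(m)|\delta_k^{-1/2}(t_m).$$
The implied constant is independent of $n$, because the integrals over $\mathcal K$ and over the $a_i$ with $i>k$ are exactly those in $\|\Psi\|^2$. The sum over $m$ is $e^{O(n)}$.

By \eqref{Pnorm} and Lemma \ref{support}, both $\mathcal P[\Phi_\nu^\sharp]$ and $(\Phi_\nu^\sharp)^Z$ have norm $O_A(e^{-An}\|\mathcal P\|)$ for every $A$. The same lemma gives
$$\langle\mathcal P[\Phi_\nu^\flat],\mathcal P[\Phi_{\nu'}^\flat]\rangle=\langle(\Phi_\nu^\flat)^Z,(\Phi_{\nu'}^\flat)^Z\rangle.$$
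The proposition now follows from \eqref{parseval}, \eqref{Phinorm} and the first bound in Lemma \ref{diag}. \qed

\section{A polynomial upper bound}\label{sec:poly}

\begin{prop}\label{poly}
For $p\ge p_0(k)$ and $|t|\le4r$ we have $\cE(t)\ll n^C$.
\end{prop}

\begin{proof}
Let $\eta>0$ be a small absolute constant. By \eqref{convex} and \eqref{Cmom} with $A=4k+7k/\eta$, the $\pi$ with $\cC(\pi)>p^{\eta n}$ contribute at most $p^{6kn}p^{-7kn}C_A^n\le1$.

For any other $\pi$, Lemma \ref{Slem} gives
$$|L(\tfrac12+it,\pi)|=\Big|\int S(y)\,dy\Big|\ll\sqrt n\,\|S\|+1,$$
where $\|\cdot\|$ is the norm of $L^2(\R)$. So we may assume $\|S\|\ge1$. Let $U=[-n,\frac45\cL]$. We claim that every polynomial $R$ of degree less than $k$ whose coefficient vector has norm one satisfies
\begin{equation}\label{carleman}
\|R(\partial)S\|_{L^2(U)}\gg n^{-C}\|S\|.
\end{equation}

The Fourier transform of $e^{-\sigma y}S(y)$ is $K(\sigma+i\tau)L(\frac12+\sigma+it+i\tau,\pi)$. By \eqref{tail}, the range $|\tau|>3r$ contributes $O(p^{-n})$ to each norm below. Let $0\le\sigma\le1/2$. On $|\tau|\le3r$ we compare the lines $\pm\sigma$ by \eqref{fe} and \eqref{logder}. For $\eta$ small and $p$ large this gives
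$$\|e^{\sigma y}S\|\le e^{6\sigma\cL/5}\|e^{-\sigma y}S\|+O(p^{-n}).$$
Since $\|S\|^2\le\|e^{\sigma y}S\|\,\|e^{-\sigma y}S\|$, it follows that $\|e^{-\sigma y}S\|\gg e^{-3\sigma\cL/5}\|S\|$.

Choose $\sigma$ with $0\le\sigma\cL-5(k+1)\log n\le k$ at distance at least $1/(2\cL)$ from the real part of every root of $R$. Then $|R(\sigma+i\tau)|\gg n^{-k}$ for $|\tau|\le3r$. By Plancherel's theorem,
$$\|e^{-\sigma y}R(\partial)S\|\gg n^{-k}e^{-3\sigma\cL/5}\|S\|,\qquad\|R(\partial)S\|\ll\|S\|.$$
The range $y>\frac45\cL$ contributes $O(e^{-4\sigma\cL/5}\|S\|)$ to the first norm. This is smaller than the lower bound by a factor $\gg n$. On $U$ we have $e^{-\sigma y}\le e^{\sigma\cL}\ll n^{5(k+1)}$. This proves \eqref{carleman}.

By \eqref{carleman}, every eigenvalue of the Gram matrix of $S,S',\dots,S^{(k-1)}$ in $L^2(U)$ is $\gg n^{-2C}\|S\|^2$. Expanding its determinant, we obtain
$$\|S\|^{2k}\ll n^{2kC}\int_{U^k}\big|\det\big(S^{(j-1)}(y_i)\big)\big|^2\,dy.$$
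A point mass in $U^k$ is admissible. By Proposition \ref{orth} and Lemma \ref{diag}, the harmonic average of the integrand is $O(n^{k^2})$.
\end{proof}

We enlarge $p_0(k)$ so that Proposition \ref{poly} also holds with $2k$ in place of $k$.

\section{Conclusion of the proof of Theorem \ref{shifted}}\label{sec:end}

Fix a Schwartz function $\omega$ such that $\widehat\omega(y)=\int\omega(s)e^{-isy}\,ds$ is supported in $(-\frac12,\frac12)$ and $\widehat\omega(0)=1$. We do not yet know the order of magnitude of $\cE$, so we work with a general normalization $V$.

\begin{prop}\label{limit}
Let $t_0=t_0(n)\in[-\frac52,\frac52]$ and $V=V(n)\ge\cL^{k^2}$. Suppose that
\begin{equation}\label{hyp}
\cE(t)\le V(1+n|t-t_0|)^C\qquad(|t|\le4r).
\end{equation}
Then, for fixed $x,x'\in\R^k$,
\begin{gather}
\int_{-\cL}^{\cL}\omega(s)\,\cE(t_0+s/\cL;x,x')\,ds=\cM(t_0;x,x')+o(V),\label{lim1}\\
\cE(t_0)=\cM(t_0)\big(1+O_k((\log p)^{-1/2})\big)+o(V).\label{lim2}
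\end{gather}
\end{prop}

\begin{proof}
We may pass to subsequences. So assume that $t_0$ converges, that $\ell(t_0)\to\ell$, and that $(1-1/p)^{k^2}\cL^{k^2}/V\to\theta\in[0,1]$. Put $\eps=C_0/\log p$, with an absolute $C_0\ge1$ such that $\ell-\eps\le1-2/\log p$ and $|\ell-1|\le\eps$.

\emph{The limit.} With $S=S_{\pi,t_0}$, let
$$T^{(n)}(y,y')=\frac1V\sumh_{\pi\in\mathcal F_n}\prod_{i=1}^k\cL S(\cL y_i)\,\overline{\cL S(\cL y_i')}.$$
By Lemma \ref{Slem},
$$\widehat T^{(n)}(x,x')=V^{-1}\cE(t_0;x,x')\prod_iK(ix_i/\cL)K(ix_i'/\cL).$$
H\"older's inequality, \eqref{hyp}, \eqref{tail} and \eqref{Cmom} bound this by a fixed polynomial in $(x,x')$. Along a subsequence, $T^{(n)}$ therefore converges to a tempered distribution $T$. By \eqref{Sbound} and \eqref{Cmom}, the mass of $|T^{(n)}|$ outside a fixed compact set tends to zero. Hence $T$ has compact support, and
\begin{equation}\label{pointwise}
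V^{-1}\cE(t_0;x,x')\longrightarrow\widehat T(x,x')\quad\text{for all }x,x'.
\end{equation}

\emph{Symmetry.} Put $\Lambda_\pi(x)=e^{i\ell x/2}L(\frac12+it_0+ix/\cL,\pi)$. By \eqref{fe} and Proposition \ref{arch},
$$\Lambda_\pi(x_1)\overline{\Lambda_\pi(x_1')}=(1+o(1))\Lambda_\pi(x_1')\overline{\Lambda_\pi(x_1)}$$
outside a set of $\pi$ of weight $O(n^{-A})$, for any fixed $A$. That set contributes $o(1)$ to $\cE(t_0;x,x')$, by H\"older's inequality and Proposition \ref{poly} for $2k$. So $e^{i\ell(\Sigma x-\Sigma x')/2}\widehat T$ is symmetric in its $2k$ variables. Equivalently, $T$ is invariant under all permutations of the coordinates of
$$v=(y_1-\tfrac\ell2,\dots,y_k-\tfrac\ell2,\ \tfrac\ell2-y_1',\dots,\tfrac\ell2-y_k').$$
On the support of $T$ we have $y_i,y_i'\ge-\eps$. By symmetry, $|v_i|\le\ell/2+\eps$ there for every $i$. By Lemma \ref{rmt}, the difference $T^*=T-\theta T_\ell$ has the same symmetry and the same bound on its support.

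\emph{Orthogonality.} Define $\cQ(\varphi,\varphi')=DT(\varphi\otimes\overline{\varphi'})$. If $\nu,\nu'$ are obtained from $\varphi,\varphi'$ as in Lemma \ref{diag}, then
$$\cQ(\varphi,\varphi')=\lim\frac{\cL^{k(k+1)}}V\sumh_{\pi\in\mathcal F_n}F_\nu(\pi)\overline{F_{\nu'}(\pi)}.$$
This holds for all test functions, so $\cQ$ is positive semi-definite. Proposition \ref{orth} and Lemma \ref{diag} show that
\begin{equation}\label{known}
DT^*=0\quad\text{on the open set where all }y_i,y_i'<\ell-\eps.
\end{equation}

\emph{Uniqueness.} We claim that $T^*=0$ where $|\Sigma y-\Sigma y'|<1/2$. Multiply $T^*$ by a smooth function of $\Sigma y-\Sigma y'=\Sigma v$ with support in $(-\frac12,\frac12)$, and call the result $T^{**}$. It is still symmetric in $v$. The multiplication commutes with $D$, because $D$ is a polynomial in the differences $\partial_{y_i}-\partial_{y_j}$ and $\partial_{y_i'}-\partial_{y_j'}$. So $T^{**}$ also satisfies \eqref{known}.

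Suppose that $T^{**}\ne0$, and let $v$ be an extreme point of the convex hull of its support. By symmetry we may assume $v_1\le\dots\le v_{2k}$. A non-zero differential operator with constant coefficients does not change the convex hull of the support of a compactly supported distribution \cite[Theorem 7.3.9]{Ho}. Hence $v$ lies in the support of $DT^{**}$. By \eqref{known}, either $v_k\ge\ell/2-\eps$ or $v_{k+1}\le-\ell/2+\eps$. In both cases
$$|\Sigma v|\ge(k+1)(\ell/2-\eps)-(k-1)(\ell/2+\eps)=\ell-2k\eps>\tfrac12,$$
since $p\ge p_0(k)$. This contradiction proves the claim.

\emph{The two formulas.} By \eqref{pointwise}, \eqref{hyp} and dominated convergence, the left side of \eqref{lim1}, divided by $V$, tends to
$$T\big(\widehat\omega(\Sigma y-\Sigma y')e^{-ix\cdot y+ix'\cdot y'}\big).$$
By the claim we may replace $T$ by $\theta T_\ell$, which is supported on $\Sigma y=\Sigma y'$. The limit is therefore $\theta R_\ell(x,x')$. This is \eqref{lim1}.

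The claim also gives $\cQ(\varphi,\varphi)=\theta\cQ_\ell(\varphi,\varphi)$ whenever $\Sigma y$ varies by less than $1/2$ on the support of $\varphi$. Take a partition of unity in $\Sigma y$; only $O_k(1)$ pieces meet the support of $T$. Since $\cQ$ is semi-definite, we obtain
$$|\cQ(\varphi,\varphi')|\ll_k\theta\,\|\varphi\|_{L^2([0,\ell]^k)}\|\varphi'\|_{L^2([0,\ell]^k)}$$
for all smooth $\varphi,\varphi'$. The form $\theta\cQ_\ell$ satisfies the same bound.

Now $D(\Delta(y)\Delta(y'))$ is a non-zero constant. So $T^*(1)$ is a constant multiple of $(\cQ-\theta\cQ_\ell)(\Delta,\Delta)$. Write $\Delta=\varphi_1+\varphi_2$, where $\varphi_1$ is supported in $(-\infty,\ell-\eps)^k$ and $\|\varphi_2\|_{L^2([0,\ell]^k)}\ll_k\sqrt\eps$. The pair $(\varphi_1,\varphi_1)$ contributes nothing, by \eqref{known}. Hence $T^*(1)\ll_k\theta\sqrt\eps$, which is \eqref{lim2}.
\end{proof}

We can now finish the proof of Theorem \ref{shifted}. Put $\cE^*(t)=\cE(t)+\cL^{k^2}$. By Proposition \ref{poly}, $\cE^*(t)\ll n^C$ for $|t|\le4r$, with some $C\ge1$. Given $t_1=t_1(n)\in[-2,2]$, let $t_0$ maximize
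$$\cE^*(t)(1+n|t-t_1|)^{-2C}$$
over $|t|\le4r$, and put $V=\cE^*(t_0)$. Then $t_0-t_1\ll n^{-1/2}$, and
$$\cE^*(t)\le V\Big(\frac{1+n|t-t_1|}{1+n|t_0-t_1|}\Big)^{2C}.$$
So \eqref{hyp} holds, with this $V$, both for the centre $t_0$ and for the centre $t_1$.

At $t_0$, formula \eqref{lim2} reads $V\le O(n^{k^2})+o(V)$. Hence $V\ll n^{k^2}$. Since the sequence $t_1$ was arbitrary, $\cE(t)\ll n^{k^2}$ for $|t|\le2$. For the same reason \eqref{lim1} and \eqref{lim2} hold uniformly for centres in $[-1,1]$, with error $o(n^{k^2})$. This proves the second assertion of the theorem.

For the first, integrate \eqref{lim1} over centres in $I$. The range $|s|>\cL/2$ is negligible, by Proposition \ref{poly} and the decay of $\omega$. For smaller $s$, translating $I$ by $s/\cL$ changes $\int_I\cE(t;x,x')\,dt$ by $O(|s|n^{k^2-1})$. Since $n|I|\to\infty$, the theorem follows. \qed

\appendix

\section{Proof of Proposition \ref{arch}}\label{app:toda}

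Put $D_i=a_i\,\partial/\partial a_i$ and $Y_i=4\pi^2a_i^2/a_{i+1}^2$. Define operators by $\mathsf A_0=1$, $\mathsf A_1(z)=z-D_1$ and
$$\mathsf A_j(z)=(z-D_j)\mathsf A_{j-1}(z)+Y_{j-1}\mathsf A_{j-2}(z).$$
The coefficients of $\mathsf A_n(z)$ are the commuting Hamiltonians of the open quantum Toda chain. They are the radial parts, on spherical Whittaker functions, of generators of the centre of the enveloping algebra \cite{Ko,KhL}. If $W$ is such a function with parameters $\mu_j$, then $\delta_n^{-1/2}W$ is an eigenfunction of the transpose of $\mathsf A_n(z)$, with eigenvalue $\prod_j(z+\mu_j)$. Twisting by the sign of the determinant does not change $W$ on positive diagonal matrices.

Thus each symmetric polynomial $s(\mu)$ corresponds to a differential operator $\mathsf s$, and replacing $f$ by $\mathsf sf$ multiplies $\int\mathcal P_f\phi$ by $s(\mu)$. By Lemma \ref{support} and \eqref{Pnorm},
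\begin{equation}\label{transfer}
\sumh_{\pi\in\mathcal F_n}|s(\mu)|^2=\frac{\|\mathcal P_{\mathsf sf_0}\|^2}{\|\mathcal P\|^2}\le Cn\,\frac{\|\mathsf sf_0\|^2}{\|f_0\|^2},
\end{equation}
where the last two norms are taken against $\prod da_i/a_i$.

\subsection{The bound \eqref{Cmom}}
The operator $\mathsf A_n(2)$ is a sum of at most $2^n$ tensor products of the one-variable operators $2-D_i$ and $2\pi a_i^{\pm2}$. For a positive integer $A$, the function $\mathsf A_n(2)^Af_0$ is therefore a sum of at most $2^{An}$ product functions, each of norm at most $C_A^n\|f_0\|$. Since $\cC(\pi)\le C^n\prod|2+\mu_j|$, the bound follows from \eqref{transfer}.

\subsection{Concentration of power sums}
Let $\mathsf H_d$ correspond to $\sum_j\mu_j^d$. Write it as a combination of monomials in the $Y_i$ and $D_i$, with the $Y_i$ on the left. Give $D_i$ degree $1$ and $Y_i$ degree $2$. Then $\mathsf H_d$ has degree at most $d$.

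Modulo the two-sided ideal generated by $Y_i$, the operator $\mathsf A_n(z)$ is the product of the corresponding operators for the variables $a_1,\dots,a_i$ and $a_{i+1},\dots,a_n$. So $\mathsf H_d$ becomes the sum of the two corresponding operators. Hence a monomial of $\mathsf H_d$ that does not contain $Y_i$ involves variables on one side only. It follows that
$$\mathsf H_d=\sum_U\mathsf h_U,$$
where $U$ runs over the intervals in $\{1,\dots,n\}$ with at most $d$ elements, and $\mathsf h_U$ acts on the variables indexed by $U$. Up to relabelling, $\mathsf h_U$ depends only on $d$ and $|U|$.

Let $\langle\mathsf h_U\rangle=\langle\mathsf h_Uf_0,f_0\rangle/\|f_0\|^2$. Replacing each $\rho_i$ by $\rho$ changes this by $O_d(2^{-w_i})$, for any $i\in U$. So $\sum_U\langle\mathsf h_U\rangle=nM_d+O_d(1)$ for an absolute constant $M_d$.

Since $f_0$ is a product function, a product of operators $\mathsf h_U-\langle\mathsf h_U\rangle$ and their adjoints has mean zero unless every interval meets another one. Hence $\|(\mathsf H_d-nM_d)^Af_0\|^2\ll_{d,A}n^A\|f_0\|^2$. By \eqref{transfer} and Chebyshev's inequality, for any $\eps,A>0$ we have
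\begin{equation}\label{powersums}
\Big|\frac1n\sum_j\mu_j^d-M_d\Big|\le\eps
\end{equation}
outside a set of weight $O_{d,\eps,A}(n^{-A})$.

\subsection{Growth of the constants}
We show that $|M_{2s}|\le(Cs)^{2s}$. Normalize $\rho$ to have norm one. Let $E_l$ be the mean of $\mathsf H_{2s}$ for the chain of length $l$ and the function $\rho^{\otimes l}$. Counting intervals gives $M_{2s}=E_{2s}-E_{2s-1}$.

The representation $L^2(N_l(\R)\backslash G_l(\R),\psi)$ is tempered, because $N_l(\R)$ is amenable. On its spherical spectrum the $\mu_j$ are purely imaginary, so $|\sum\mu_j^{2s}|\le|\sum\mu_j^2|^s$. Hence $|E_l|\le\|\mathsf H_2^s\rho^{\otimes l}\|$, where $\mathsf H_2=\sum D_i^2-2\sum Y_i$.

Apply to $\rho$ a product of $e\ge1$ operators, each equal to $a\,d/da$ or $a^{\pm2}$. The result has the form $\rho\sum_{|j|\le e}c_ja^{2j}$, and each step multiplies $\sum|c_j|e^{|j|}$ by at most $Ce$. Since $\|a^{2j}\rho\|\le(Ce)^{|j|}$, the result has norm at most $C^ee!$.

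Now expand $\mathsf H_2^s$ into words. Suppose that a word contains $D_i^2$ exactly $r_i$ times and $Y_i$ exactly $r_i'$ times. It acts on the $i$-th variable by $2r_i+r_i'+r_{i-1}'$ such operators. So it contributes at most $C^s\prod(r_i!\,r_i'!)^2$. There are $s!/\prod r_i!\,r_i'!$ words of this type, and at most $C^s$ types when $l\le2s$. Therefore $|E_l|\le C^s(s!)^2$, as required.

\subsection{The conductor}
Consider a sequence of probability measures on the strip $|\tRe\mu|\le1/2$ along which $\int\mu^d$ tends to $M_d$ for every $d$. Such sequences exist by \eqref{powersums}. For $|\mu|\ge4s$ in the strip we have $\tRe(-\mu^2)^s\ge\frac12|\mu|^{2s}$. So $\limsup\int|\mu|^{2s}\le(Cs)^{2s}$.

The sequence is therefore tight. Any limit $\varrho$ has moments $M_d$ and satisfies $\int e^{c|\mu|}d\varrho<\infty$ for some $c>0$. The function $x\mapsto\int e^{x\mu}d\varrho$ is then holomorphic near the real axis, so it is determined by the $M_d$. By Gauss's formula
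$$\frac{\Gamma'}\Gamma(s)=\int_0^\infty\Big(\frac{e^{-x}}x-\frac{e^{-sx}}{1-e^{-x}}\Big)dx,$$
the continuous function
$$\fc(t)=2\tRe\int\frac{\Gamma_\R'}{\Gamma_\R}(\tfrac32+it+\mu)\,d\varrho(\mu)$$
is the same for every limit $\varrho$. So the corresponding integrals converge to $\fc(t)$ along the whole sequence, uniformly for $|t|\le3$.

It follows that, for each $\eps>0$, finitely many conditions of the form \eqref{powersums} imply $|\cL_\pi(t)-n(\log p+\fc(t))|\le\eps n$ for $|t|\le3$ and large $n$. This completes the proof. \qed

\section{A summation formula}\label{app:eis}

The constructions here are of a standard kind; compare the Fourier expansion of Piatetski-Shapiro and Shalika \cite{Sha}. We include proofs because we need the dependence on $\alpha$.

Over a local field or over $\A$, let $I_j(\alpha)$ be the space of smooth functions on $G_j$ with
$$s(bg)=\delta_j^{-1/2}(b)\prod_i|b_i|^{\alpha_i}s(g)\qquad(b\in B_j^-).$$
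When $\tRe(\alpha_{i+1}-\alpha_i)>1$ for all $i$, the Jacquet integral and the Eisenstein series
$$W_s(g)=\int_{N_j}s(ug)\bar\psi(u)\,du,\qquad E(g;s)=\sum_{\gamma\in B_j^-(\Q)\backslash G_j(\Q)}s(\gamma g)$$
converge absolutely. We use them only in this range. Let $R$ denote right translation.

\begin{lem}\label{sections}
Let $F$ be $\R$ or $\Q_p$. Let $\xi$ be a smooth function on $P_j(F)$ that transforms by $\psi$ under $N_j(F)$ on the left and is compactly supported modulo $N_j(F)$. There are sections $s_{\xi,\alpha}\in I_j(\alpha)$, linear in $\xi$, with the following properties.
\begin{enumerate}
\item The value $s_{\xi,\alpha}(g)$ is entire in $\alpha$. For $g$ in a compact set and $\tRe\alpha$ bounded, it and its derivatives in $g$ are $\ll(1+|\alpha|)^{O(1)}$, uniformly for $\xi$ in a bounded set.
\item The map $\xi\mapsto s_{\xi,\alpha}$ commutes with right translation by $P_j(F)$.
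\item The Jacquet integral of $s_{\xi,\alpha}$ equals $\xi$ on $P_j(F)$.
\end{enumerate}
\end{lem}

\begin{proof}
For $j=1$ take $s(g)=\xi(1)|g|^{\alpha_1}$. Let $j\ge2$, and put $\alpha'=(\alpha_1,\dots,\alpha_{j-1})$ and $e=e_{j-1}$. Let $u(x)\in N_j$ have the column $x\in F^{j-1}$ above its last diagonal entry, and zeros elsewhere off the diagonal.

Let $\Omega\subset G_j$ be the open set where the top left block $h$ of size $j-1$ is invertible. Each $g\in\Omega$ has the form $\bar u\operatorname{diag}(h,z)u(x)$ with $\bar u$ lower unitriangular. A section that vanishes outside $\Omega$ is determined by the functions
$$s_x(h)=|\det h|^{1/2}s(hu(x)),\qquad s_x\in I_{j-1}(\alpha').$$
Put $\hat s(v)=\int s_x\bar\psi(vx)\,dx$. Changing variables in the Jacquet integral gives
\begin{equation}\label{jacquet}
W_s(h)=|\det h|^{1/2}W_{\hat s(eh)}(h)\qquad(h\in G_{j-1}).
\end{equation}

For $h\in G_{j-1}(F)$, define $\xi_h$ on $P_{j-1}(F)$ by $\xi_h(h')=|\det h'h|^{-1/2}\xi(h'h)$. We define $s=s_{\xi,\alpha}$ by
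\begin{equation}\label{recursion}
\hat s(eh)=R(h)^{-1}s_{\xi_h,\alpha'},\qquad\hat s(0)=0.
\end{equation}
By (2) for $j-1$, the right side depends only on $eh$. By (1) for $j-1$, the function $\hat s$ is smooth and compactly supported away from $0$, with all derivatives polynomially bounded in $\alpha$. So $s_x$ decreases rapidly in $x$, and has compact support in $x$ if $F=\Q_p$.

For $g$ in a compact subset of $G_j(F)$, the maximal minors of its first $j-1$ rows show that $|\det h|^{-1}\asymp1+\|x\|$. Hence $h^{\pm1}$, $z^{\pm1}$ and the derivatives of $h,z,x$ with respect to $g$ are bounded by powers of $1+\|x\|$. So $s$, extended by zero, is smooth and satisfies (1).

Right translation of $s$ by $u(x_0)$ multiplies $\hat s(v)$ by $\psi(vx_0)$. Right translation by $h_0\in G_{j-1}(F)$ replaces $\hat s(v)$ by $|\det h_0|^{1/2}R(h_0)\hat s(vh_0)$. Translating $\xi$ has the same effects on \eqref{recursion}, which proves (2). Finally, \eqref{jacquet} gives $W_s(h)=|\det h|^{1/2}\xi_h(1)=\xi(h)$, which is (3).
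\end{proof}

\begin{lem}\label{voronoi}
Let $s\in I_j(\alpha)$ be a factorizable adelic section whose component at $p$ is of the form $s_{\xi,\alpha}$. If $g\in G_j(\A)$ and $g_p\in P_j(\Q_p)$, then
$$\sum_{\gamma\in N_j(\Q)\backslash P_j(\Q)}W_s(\gamma g)=E(g;s).$$
\end{lem}

\begin{proof}
The case $j=1$ is trivial, and we use induction on $j$. By Lemma \ref{sections}(2) we may take $g=1$. The set $\Omega$ is stable under right translation by $P_j$, and $s_p$ vanishes outside it. Therefore
$$E(u(x);s)=\sum_{x_0\in\Q^{j-1}}E(1;s_{x+x_0}).$$
Expanding in a Fourier series on $(\A/\Q)^{j-1}$ gives $E(1;s)=\sum_{v\in\Q^{j-1}}E(1;\hat s(v))$.

The term $v=0$ vanishes, by \eqref{recursion} at $p$. Write each other $v$ as $e\gamma$ with $\gamma\in P_{j-1}(\Q)\backslash G_{j-1}(\Q)$. Its term equals $E(1;R(\gamma)\hat s(e\gamma))$. By \eqref{recursion}, the induction hypothesis applies to this section. With \eqref{jacquet}, it shows that the term equals
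$$\sum_{\gamma'\in N_{j-1}(\Q)\backslash P_{j-1}(\Q)}W_s(\gamma'\gamma).$$
Summing over $\gamma$ proves the lemma.
\end{proof}

\end{document}
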